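\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),leftmargin=*}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{main}[equation]{Main Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{fact}[equation]{Fact}
\newtheorem{facts}[equation]{Facts}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\BP}[1]{BP\langle #1\rangle}
\newcommand{\TO}{\longrightarrow}
\newcommand{\op}{\mathrm{op}}
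\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\can}{can}

\title{On Krull's height theorem for associative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a version of Krull's height theorem for associative ring spectra.
More precisely, let $A$ be a nonzero connective $p$-local $E_1$-ring spectrum with finite mod~$p$ Betti numbers that is acyclic for the Morava $K$-theories $K(0),\dots,K(n-1)$.
We show that the homology of~$A$ and the homotopy of its bar construction together grow at least like a polynomial of degree~$n$, and that this degree is optimal.
In particular, the chromatic type of a finite connective ring spectrum is at most the complexity of its homology algebra.
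The same method gives a height theorem for noncommutative algebras over every regular local ring.
Our main tool is a factorization through truncated circle fixed points of topological Hochschild homology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1928 Krull proved that a prime ideal minimal over $c$ elements of a noetherian ring has height at most~$c$~\cite{Krull}.
Over a regular local ring~$R$ with residue field~$k$, this can be said without mentioning the elements.
Their Koszul complex~$S$ is a differential graded $R$-algebra.
Its fiber $F=k\otimes_R S$ is an exterior algebra on $c$ generators, so the dimension of $\Tor^F_{\leq N}(k,k)$ grows like~$N^c$.
Krull's theorem says that this rate of growth bounds the codimension of the support of~$S$.

The second formulation makes sense in stable homotopy theory.
The $p$-local sphere takes the place of~$R$, and the fiber of a ring spectrum is its mod~$p$ homology.
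By the thick subcategory theorem~\cite{HS}, the role of codimension is played by the chromatic type.
The usual proofs of Krull's theorem are not available here.
Ring spectra are rarely commutative, and they do not come with a list of equations.

In this paper we show that the theorem survives nonetheless, and that associativity is all it needs.
This is Main Theorem~\ref{thm:main}.
It restricts which graded algebras can be the homology of a ring spectrum of a given type.

Our tool is the action of the circle group~$\IT$ on topological Hochschild homology.
For a spectrum~$X$ with $\IT$-action we write
\[
X^{[N]}=\map\bigl(S(\IC^N)_+,X\bigr)^{h\IT}.
\]
Since $\IT$ acts freely on the sphere $S(\IC^N)$, this spectrum is built from only $N$ shifted copies of~$X$; see Section~\ref{sec:fixed}.
It is therefore small when $X$ is small.
The following result, proved in Section~\ref{sec:THH}, says that for $X=\THH(A)$ it cannot be too small.
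Here $\can\colon\IS^{[N]}\to(\IZ/p^e)^{[M]}$ is induced by the unit $\IS\to\IZ/p^e$ and the inclusion $S(\IC^M)\subseteq S(\IC^N)$, and $\IT$ acts trivially on $\IS$ and~$\IZ/p^e$.

\begin{theorem}
\label{thm:factor}
Let $A$ be a ring spectrum with a ring map to the matrix ring $\Mat_\delta(\IF_p)$ for some $\delta\geq1$.
Let $M,e\geq1$ and $N=M+e$.
Then $\delta\cdot\can$ factors as
\[
\IS^{[N]}\TO\THH(A)^{[N]}\TO(\IZ/p^e)^{[M]},
\]
where the first map is induced by the unit of~$A$.
\end{theorem}

The exponent~$e$ is arbitrary, even if $p=0$ in~$A$.
So the truncated fixed points see a neighborhood of the closed point whose radius grows linearly with~$N$.
They replace the powers of an ideal in the proof of Krull's theorem by Hilbert--Samuel functions.

The main theorem requires some notation.
A $p$-local spectrum~$A$ has \emph{type at least~$n$} if $K(i)_*A=0$ for $0\leq i<n$, where $K(0)$ is rational homology.
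Let $A$ be a connective $p$-local ring spectrum whose mod~$p$ homology groups are finite.
Let $\overline A$ be the quotient of the finite ring $H_0(A;\IF_p)$ by its radical, and put $F=\IF_p\wedge A$.
Define
\[
h_i(A)=\dim_{\IF_p}H_i(A;\IF_p)
\qquad\text{and}\qquad
\beta_j(A)=\dim_{\IF_p}\pi_j\bigl(\,\overline A\wedge_F\overline A\,\bigr).
\]
If $H_0(A;\IF_p)=\IF_p$, then $\overline A\wedge_F\overline A$ is the bar construction of~$F$, and the $\beta_j(A)$ are the Betti numbers of its Koszul dual.

\begin{main}
\label{thm:main}
Let $p$ be a prime and $n\geq1$.
Let $A$ be a nonzero connective $p$-local $E_1$-ring spectrum whose mod~$p$ homology groups are finite.
If $A$ has type at least~$n$, then there is a constant $c>0$ such that
\[
\sum_{i+j\leq N}h_i(A)\,\beta_j(A)\ \geq\ c\,N^n
\qquad\text{for all }N\geq1.
\]
\end{main}

The proof is completed in Section~\ref{sec:proof}.
Two extreme cases are of particular interest: the case where almost all $h_i$ vanish, and the case where almost all $\beta_j$ vanish.

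For the first, let $\Gamma$ be a finite-dimensional graded algebra with semisimple quotient~$\overline\Gamma$.
Its \emph{complexity} is the least integer $d\geq0$ such that
$\sum_{s\leq N}\dim\Tor^\Gamma_s(\overline\Gamma,\overline\Gamma)=O(N^d)$, and is infinite if there is no such~$d$.

\begin{corollary}
\label{cor:finite}
Let $A$ be a nonzero connective $E_1$-ring spectrum whose underlying spectrum is a $p$-local finite spectrum of type~$n$.
Then the algebra $H_*(A;\IF_p)$ has complexity at least~$n$.
In particular, if it is a tensor product of $d$ algebras of the form $\IF_p[x]/x^m$ with $|x|>0$, for example an exterior algebra on $d$ generators, then $n\leq d$.
\end{corollary}

For the second, recall that a pointed map $f\colon X\to B^2GL_1(\IS^\wedge_p)$ gives an $E_1$-ring spectrum, the Thom spectrum of~$\Omega f$; see~\cite{AB}.

\begin{corollary}
\label{cor:Thom}
Let $X$ be a simply connected finite complex, and let $A$ be the Thom spectrum of~$\Omega f$ for some~$f$ as above.
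If $A$ is nonzero and has type at least~$n\geq1$, then there is a constant $c>0$ such that
\[
\sum_{i\leq N}\dim H_i(\Omega X;\IF_p)\ \geq\ c\,N^n
\qquad\text{for all }N\geq1.
\]
In particular, if $X$ is a product of $d$ spheres, then $n\leq d$.
\end{corollary}

\begin{proof}[Proof of Corollaries~\ref{cor:finite} and~\ref{cor:Thom} from Main Theorem~\ref{thm:main}]
For Corollary~\ref{cor:finite} we may assume $n\geq1$.
The sum of all $h_i(A)$ is finite, so $\sum_{j\leq N}\beta_j(A)\geq c'N^n$ for some $c'>0$.
The K\"unneth spectral sequence
\[
\Tor_{s,t}^{H_*(A;\IF_p)}(\overline A,\overline A)\ \Longrightarrow\ \pi_{s+t}(\overline A\wedge_F\overline A)
\]
lies in the first quadrant.
Hence $\sum_{j\leq N}\beta_j(A)\leq\sum_{s\leq N}\dim\Tor_s$, which is the first claim.
For $\IF_p[x]/x^m$ each $\Tor_s$ has dimension at most one, so a tensor product of $d$ such algebras has complexity at most~$d$.

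In Corollary~\ref{cor:Thom} the ring $\pi_0A$ is nonzero and killed by a power of~$p$, so $H_0(A;\IF_p)\neq0$.
This group is the group of coinvariants of~$\IF_p$ under the orientation character $\pi_2X\to\IF_p^\times$.
Hence the character is trivial.
As $X$ is simply connected, the composition of~$f$ with the map to $B^2GL_1(\IF_p)=K(\IF_p^\times,2)$ is null.
It follows that $F\simeq\IF_p\wedge\Omega X_+$ as $\IF_p$-algebras, and that $\IF_p\wedge_F\IF_p\simeq\IF_p\wedge X_+$.
So $h_i(A)=\dim H_i(\Omega X;\IF_p)$, and the sum of all $\beta_j(A)$ is finite.
This gives the inequality.
For a product of $d$ spheres its left-hand side is $O(N^d)$.
\end{proof}

The exponent~$n$ is optimal.
The ring spectrum $y(n)$ is a Thom spectrum over $\Omega J_{p^n-1}S^2$ and has type at least~$n$.
Its homology is a polynomial algebra on $n$ generators, tensored with a finite exterior algebra if $p$ is odd~\cite{MRS}.
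So for $y(n)$ the sums in Main Theorem~\ref{thm:main} and Corollary~\ref{cor:Thom} are $O(N^n)$.
Connectivity cannot be dropped from Corollary~\ref{cor:finite}.
The endomorphism ring of a finite spectrum of type~$n$ again has type~$n$, and its homology is a matrix algebra.

The method also applies over regular local rings, where it extends Krull's theorem to noncommutative algebras.

\begin{theorem}
\label{thm:regular}
Let $R$ be a regular local ring with residue field~$k$.
Let $S$ be a connective $E_1$-algebra over~$R$ such that $\bigoplus_i\pi_iS$ is a finitely generated $R$-module and $\pi_0S$ is a local ring with residue field~$k$.
Put $F=k\otimes_RS$.
Then for every minimal prime~$\fp$ in the support of~$S$ there is a constant $c>0$ such that
\[
\sum_{j\leq N}\dim_k\pi_j(k\otimes_Fk)\ \geq\ c\,N^{\height\fp}
\qquad\text{for all }N\geq1.
\]
\end{theorem}

For Koszul complexes this is Krull's theorem over~$R$.
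It also applies to every associative deformation of an exterior algebra that is connective, where there need not be any equations to count.

We now describe the earlier work on which these results rest.
The best known topological relative of Krull's theorem is the inequality of Allday and Halperin~\cite{AH}, which bounds the rank of an almost free torus action on a rationally elliptic space.
Its proof uses strictly commutative models.
Recently VandeBogert~\cite{Van} proved Carlsson's conjecture at the prime~$2$ by estimating a length in two ways, once through a Tate construction and once cell by cell.
Our argument has the same outline.
The computation that we estimate against is B\"okstedt periodicity, in the form given by Nikolaus and Scholze~\cite{NS}.
The principle that circle fixed points of~$\THH$ lift characteristic~$p$ to characteristic~$0$ is central to~\cite{BMS} and~\cite{PV}.
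The detection of the classes~$v_i$ in circle fixed points is a key point in the work of Hahn and Wilson~\cite{HW}.
For Theorem~\ref{thm:regular} we use $\THH$ relative to spherical polynomial rings, as in~\cite{BMS} and~\cite{KN}.
We do not know of an earlier source for the growth estimates stated above.

Our starting point was the work of Reich and Varisco~\cite{RV}, who lift the Adams isomorphism to the point-set level in order to study fixed points of~$\THH$ and assembly maps for topological cyclic homology.
We end by saying what we do not prove.
We obtain nothing new about assembly maps.
We have also not been able to prove the analog of Corollary~\ref{cor:Thom} for finite groups.
This is the conjecture that a free action of $(\IZ/p)^r$ on a product of $d$ spheres forces $r\leq d$.
It holds for $p=2$ by~\cite{Van}, but our method does not reach odd primes.

\subsection*{Structure of the article}
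Section~\ref{sec:conventions} fixes notation, and Section~\ref{sec:fixed} collects the formal properties of truncated fixed points.
Theorem~\ref{thm:factor} is proved in Section~\ref{sec:THH}.
In Sections~\ref{sec:lower} and~\ref{sec:upper} we bound the truncated Brown--Peterson homology of $\THH(A)$ from below and from above, and in Section~\ref{sec:proof} we compare the bounds.
Theorem~\ref{thm:regular} is proved in Section~\ref{sec:regular}, except for the case of residue characteristic zero, which is treated in Section~\ref{sec:zero}.

\section{Conventions}
\label{sec:conventions}

We work in the $\infty$-category of spectra.
A \emph{ring spectrum} is an $E_1$-ring spectrum, and \emph{commutative} means~$E_\infty$.
We do not distinguish an ordinary ring or module from its Eilenberg--Mac Lane spectrum.
All smash and tensor products are derived.
A spectrum with $\IT$-action is a functor from $B\IT$ to spectra, and the word \emph{equivariant} refers to this category.

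We write $\ell$ for the length of a module, which may be infinite.
Before Section~\ref{sec:regular} all lengths are taken over~$\IZ_{(p)}$.
The $p$-adic valuation is denoted by~$\nu$.

We use the spectra $\BP m$ of Johnson and Wilson~\cite{JW}.
They are module spectra over~$BP$ in the homotopy category, with $\pi_*\BP m=\IZ_{(p)}[v_1,\dots,v_m]$ and $|v_i|=2p^i-2$.
With $v_0=p$ and $\BP{-1}=\IF_p$, there are cofiber sequences
\begin{equation}
\label{eq:JW}
\Sigma^{2p^m-2}\BP m\xrightarrow{\ v_m\ }\BP m\TO\BP{m-1}
\qquad(m\geq0).
\end{equation}
No multiplication on $\BP m$ is used.

\section{Truncated fixed points}
\label{sec:fixed}

\begin{definition}
Let $X$ be a spectrum with $\IT$-action and $N\geq1$.
The \emph{$N$-th truncated fixed point spectrum} of~$X$ is
$X^{[N]}=\map(S(\IC^N)_+,X)^{h\IT}$.
\end{definition}

The Adams isomorphism identifies $X^{[N]}$ with a shifted and twisted skeleton of the homotopy orbits of~$X$.
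We only need the following elementary properties.
Let $t\in\pi_{-2}\IZ^{h\IT}=H^2(B\IT;\IZ)$ be the Euler class of~$\IC$.

\begin{lemma}
\label{lem:fixed}
Let $X$ be a spectrum with $\IT$-action.
\begin{enumerate}
\item\label{i:filt}
$X^{[N]}$ has a natural finite filtration with quotients $\Sigma^{-2j}X$ for $0\leq j<N$.
\item\label{i:smash}
For every spectrum~$B$ with trivial action, $B\wedge X^{[N]}\simeq(B\wedge X)^{[N]}$ and $B^{[N]}\simeq\map(\CP^{N-1}_+,B)$.
\item\label{i:module}
Suppose that $X$ is an equivariant module over a commutative ring spectrum~$E$ with $\IT$-action.
Then the filtration in~\ref{i:filt} is one of $E^{[N]}$-modules, and $\pi_0E^{[N]}$ acts on the homotopy groups of the quotients through~$\pi_0E$.
\item\label{i:euler}
If $X$ is an equivariant module over~$\IZ$, with trivial action on~$\IZ$, then $X^{[N]}$ is the cofiber of $t^N\colon\Sigma^{-2N}X^{h\IT}\to X^{h\IT}$.
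\end{enumerate}
\end{lemma}

\begin{proof}
The space $S(\IC^N)$ is a free $\IT$-CW-complex with one equivariant cell in each of the dimensions $0,2,\dots,2N-2$, and with orbit space $\CP^{N-1}$.
This gives \ref{i:filt} and~\ref{i:smash}.
Part~\ref{i:module} is the usual multiplicativity of the skeletal filtration.
For~\ref{i:euler}, map the cofiber sequence $S(\IC^N)_+\to S^0\to S^{\IC^N}$ into~$X$ and use the Thom isomorphism.
\end{proof}

In particular, part~\ref{i:filt} gives the estimate
\begin{equation}
\label{eq:length}
\ell\bigl(\pi_0X^{[N]}\bigr)\leq\sum_{j<N}\ell(\pi_{2j}X).
\end{equation}

\section{Topological Hochschild homology}
\label{sec:THH}

For a commutative ring spectrum~$P$, relative topological Hochschild homology $\THH(-/P)$ is a symmetric monoidal functor from $P$-algebras to $P$-modules with $\IT$-action.
It commutes with base change along maps of commutative ring spectra.
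We write $\THH$ if $P=\IS$, and $\HH(-/R)$ if $P=R$ is an ordinary ring.
We rely on the following known results.

\begin{facts}
\label{facts:THH}
Let $k$ be a perfect field of characteristic~$p$.
\begin{enumerate}
\item\label{i:Morita}
There is an equivariant equivalence $\THH(\Mat_\delta(\IS))\simeq\IS$ under which the unit map $\IS\to\THH(\Mat_\delta(\IS))$ becomes $\delta$ times the identity.
\item\label{i:Z}
There is an equivariant map of commutative ring spectra $\IZ\to\THH(k)$, with trivial action on the source.
\item\label{i:Bok}
We have $\pi_*\THH(k)=k[u]$ with $|u|=2$.
For a suitable choice of~$u$ and of a lift of it,
\[
\pi_*\THH(k)^{h\IT}=W(k)[u,t]/(ut-p),
\]
where $t$ is the image of the Euler class under~\ref{i:Z}.
\end{enumerate}
\end{facts}

Fact~\ref{i:Morita} is Morita invariance together with additivity~\cite{BM}.
For \ref{i:Z} and~\ref{i:Bok} with $k=\IF_p$ see~\cite[Section~IV.4]{NS}, and for general~$k$ see~\cite[Section~6]{BMS}.

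Since $t$ is not a zero divisor, Lemma~\ref{lem:fixed}\ref{i:euler} shows that $\pi_*\THH(k)^{[N]}$ is the quotient of the ring in~\ref{i:Bok} by~$t^N$.
In degree~$-2j$ we divide by $t^Nu^{N-j}=p^{N-j}t^j$.
Thus
\begin{equation}
\label{eq:Witt}
\pi_{-2j}\THH(k)^{[N]}=W(k)/p^{N-j}\cdot t^j
\qquad\text{for }0\leq j<N.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Consider the map of $\IZ$-modules $\IZ^{[N]}\to\THH(\IF_p)^{[N]}$ given by Fact~\ref{facts:THH}\ref{i:Z}.
Its source is the free $\IZ$-module on the classes $t^j$ with $0\leq j<N$.
The homotopy groups of $(\IZ/p^e)^{[M]}$ are the groups $\IZ/p^e\cdot t^j$ with $0\leq j<M$.
For $j<M$ we have $N-j>e$.
So by~\eqref{eq:Witt} there is a homomorphism of graded groups
\[
\pi_*\THH(\IF_p)^{[N]}\TO\pi_*(\IZ/p^e)^{[M]}
\]
that sends $t^j$ to~$t^j$ for $0\leq j<M$ and is zero in all other degrees.

Every homomorphism between the homotopy groups of two $\IZ$-module spectra is induced by a module map.
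Choose such a map~$\kappa$.
A map out of a free module is determined up to homotopy by its effect on homotopy groups.
Therefore the restriction of~$\kappa$ to $\IZ^{[N]}$ is the canonical map, and the composition
\[
\IS^{[N]}\TO\IZ^{[N]}\TO\THH(\IF_p)^{[N]}\xrightarrow{\ \kappa\ }(\IZ/p^e)^{[M]}
\]
is~$\can$.

Finally, $\Mat_\delta(\IF_p)\simeq\IF_p\wedge\Mat_\delta(\IS)$.
By Fact~\ref{facts:THH}\ref{i:Morita}, the given ring map induces an equivariant map $\THH(A)\to\THH(\IF_p)$ whose composition with the unit of $\THH(A)$ is $\delta$ times the unit.
Pass to truncated fixed points and compose with~$\kappa$.
\end{proof}

\section{The lower bound}
\label{sec:lower}

We smash the factorization of Theorem~\ref{thm:factor} with~$\BP{n-1}$.
This requires control of the Hurewicz homomorphism.

\begin{fact}[\cite{Mathew}]
\label{fact:Mathew}
There is an integer $a\geq1$ such that, for all $m\geq1$, the identity map of the Postnikov section $\tau_{[1,m]}\IS_{(p)}$ is annihilated by~$p^{am}$.
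\end{fact}

\begin{lemma}
\label{lem:Hurewicz}
Let $M\geq1$, and let $Z$ be a $p$-local spectrum with $\pi_iZ=0$ for $i<-2M$.
Then the cokernel of the Hurewicz homomorphism $\pi_0Z\to H_0(Z;\IZ)$ is annihilated by~$p^{2aM}$.
\end{lemma}

\begin{proof}
The fiber of $\IS_{(p)}\to\IZ_{(p)}$ is $\tau_{\geq1}\IS_{(p)}$, so the cokernel embeds in the group $\pi_{-1}(\tau_{\geq1}\IS_{(p)}\wedge Z)$.
The spectrum $\tau_{>2M}\IS_{(p)}\wedge Z$ has no homotopy in degrees below~$1$.
Hence this group is $\pi_{-1}(\tau_{[1,2M]}\IS_{(p)}\wedge Z)$, and Fact~\ref{fact:Mathew} applies.
\end{proof}

The next estimate holds without any assumption on the type of~$A$.

\begin{proposition}
\label{prop:lower}
Let $A$ be a ring spectrum with a ring map to $\Mat_\delta(\IF_p)$, and let $n\geq1$.
Then for every $M\geq1$ and $N=(2a+2)M+\nu(\delta)$ we have
\[
\sum_{j<N}\ell\bigl(\BP{n-1}_{2j}\THH(A)\bigr)\ \geq\ \frac{M^n}{(np^n)^{n-1}}.
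\]
\end{proposition}

\begin{proof}
Write $B=\BP{n-1}$ and $e=N-M=(2a+1)M+\nu(\delta)$.
Let
\[
Z=B^{[M]}=\map(\CP^{M-1}_+,B).
\]
This is a $p$-local spectrum of finite type with no homotopy in degrees below $2-2M$.
Since $B$ has only even homotopy groups, the restriction $\pi_0B^{[N]}\to\pi_0Z$ is surjective, and $\pi_0Z$ has rank
\[
\rho=\sum_{j<M}\rank\pi_{2j}B.
\]
A monomial in $v_1,\dots,v_{n-1}$ whose exponents are all less than $M/(np^n)$ has degree less than~$2M$.
Therefore
\begin{equation}
\label{eq:rho}
\rho\geq\bigl(M/(np^n)\bigr)^{n-1}.
\end{equation}

Smash the factorization of Theorem~\ref{thm:factor} with~$B$ and use Lemma~\ref{lem:fixed}\ref{i:smash}.
We find that $\delta$ times the composition
\[
\pi_0B^{[N]}\twoheadrightarrow\pi_0Z\TO H_0(Z;\IZ)/p^e\hookrightarrow H_0(Z;\IZ/p^e)
\]
factors through $\pi_0(B\wedge\THH(A))^{[N]}$.

By Lemma~\ref{lem:Hurewicz}, the image of this multiple contains the subgroup
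\[
p^{2aM+\nu(\delta)}\cdot\bigl(H_0(Z;\IZ)/p^e\bigr).
\]
The group $H_0(Z;\IZ)$ is a finitely generated $\IZ_{(p)}$-module of rank~$\rho$.
So the subgroup has length at least $(e-2aM-\nu(\delta))\rho=M\rho$.
Together with~\eqref{eq:length} this gives
\[
M\rho\ \leq\ \ell\bigl(\pi_0(B\wedge\THH(A))^{[N]}\bigr)\ \leq\ \sum_{j<N}\ell\bigl(B_{2j}\THH(A)\bigr).
\]
Now apply~\eqref{eq:rho}.
\end{proof}

\section{The upper bound}
\label{sec:upper}

In this section $A$ and~$n$ are as in Main Theorem~\ref{thm:main}.
The hypothesis on the type enters only through the next lemma and through the fact that $A$ is rationally trivial.

\begin{lemma}
\label{lem:type}
There is a constant~$C$ such that, for all~$N$,
\[
\sum_{i\leq N}\ell\bigl(\BP{n-1}_iA\bigr)\leq C\sum_{i\leq N}h_i(A).
\]
\end{lemma}

\begin{proof}
Let $0\leq m<n$.
The spectrum $v_m^{-1}BP$ has the same Bousfield class as $K(0)\vee\dots\vee K(m)$ by~\cite[Theorem~2.1]{Ravenel}.
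So $v_m^{-1}BP_*A=0$, and $v_m^{e_m}\cdot1=0$ in $BP_*A$ for some~$e_m\geq1$.

Let $L=\BP m_*A$.
The $BP$-module structure of $\BP m$ and the multiplication of~$A$ give a pairing $BP_*A\otimes L\to L$.
Under it the element $v_m^{e_m}\cdot1$ acts as multiplication by~$v_m^{e_m}$.
Hence $v_m^{e_m}L=0$.

It follows that $L$ has a filtration with the $e_m$ quotients $v_m^sL/v_m^{s+1}L$, where $0\leq s<e_m$.
Each of them is a quotient of $L/v_mL$, shifted by a nonnegative degree.
By~\eqref{eq:JW}, $L/v_mL$ embeds in $\BP{m-1}_*A$.
Therefore
\[
\sum_{i\leq N}\ell\bigl(\BP m_iA\bigr)\leq e_m\sum_{i\leq N}\ell\bigl(\BP{m-1}_iA\bigr).
\]
The lemma follows with $C=e_0\cdots e_{n-1}$.
\end{proof}

Write $A^e=A\wedge A^\op$, and $\THH(A;L)=L\wedge_{A^e}A$ for a bimodule~$L$.

\begin{lemma}
\label{lem:bimodule}
Let $L$ be a connective $A$-bimodule whose homotopy groups are finite.
Then, for all~$m$,
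\[
\ell\bigl(\pi_m\THH(A;L)\bigr)\leq\sum_{i+j=m}\ell(\pi_iL)\,\beta_j(A).
\]
\end{lemma}

\begin{proof}
The functor $\THH(A;-)$ is exact and preserves connectivity.
So we may replace $L$ by $\tau_{\leq m}L$.
Using the Postnikov tower and a composition series of each homotopy group, we reduce to the case where $L$ is a simple discrete bimodule.

Such an~$L$ is annihilated by~$p$ and, on both sides, by the radical of $\pi_0A/p$.
So it is a simple module over $\overline A\otimes_{\IF_p}\overline A^\op$.
This algebra is semisimple because $\IF_p$ is perfect.
Hence $L$ is a direct summand of the bimodule $\overline A\otimes_{\IF_p}\overline A$.

With $F=\IF_p\wedge A$ and $F^e=F\wedge_{\IF_p}F^\op\simeq\IF_p\wedge A^e$, we have $F^e\wedge_{A^e}A\simeq F$.
Therefore
\[
\THH\bigl(A;\overline A\otimes_{\IF_p}\overline A\,\bigr)
\simeq\bigl(\overline A\otimes_{\IF_p}\overline A\,\bigr)\wedge_{F^e}F
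\simeq\overline A\wedge_F\overline A,
\]
and so $\ell(\pi_j\THH(A;L))\leq\beta_j(A)$.
\end{proof}

\begin{proposition}
\label{prop:upper}
With $C$ as in Lemma~\ref{lem:type} we have, for all~$N$,
\[
\sum_{m\leq N}\ell\bigl(\BP{n-1}_m\THH(A)\bigr)\leq C\sum_{i+j\leq N}h_i(A)\,\beta_j(A).
\]
\end{proposition}

\begin{proof}
The bimodule $L=\BP{n-1}\wedge A$ has finite homotopy groups by Lemma~\ref{lem:type}, and $\THH(A;L)\simeq\BP{n-1}\wedge\THH(A)$.
By Lemma~\ref{lem:bimodule} the left-hand side is at most
\[
\sum_{j\leq N}\beta_j(A)\sum_{i\leq N-j}\ell(\pi_iL).
\]
Apply Lemma~\ref{lem:type} to the inner sum.
\end{proof}

\section{Proof of the height theorem}
\label{sec:proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:main}]
Since $n\geq1$, the ring spectrum~$A$ is rationally trivial, and a power of~$p$ vanishes in~$\pi_0A$.
As $A\neq0$, the finite ring $H_0(A;\IF_p)=\pi_0A/p$ is nonzero.
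Let $\delta$ be its dimension.
Its regular representation gives a ring map
\[
A\TO\pi_0A\TO\Mat_\delta(\IF_p).
\]

Write $\Phi(N)=\sum_{i+j\leq N}h_i(A)\beta_j(A)$.
Propositions~\ref{prop:lower} and~\ref{prop:upper} show that, for all $M\geq1$,
\[
C\cdot\Phi\bigl((4a+4)M+2\nu(\delta)\bigr)\ \geq\ \frac{M^n}{(np^n)^{n-1}}.
\]
The function~$\Phi$ is nondecreasing, and $\Phi(0)=h_0(A)\beta_0(A)>0$.
So $\Phi(N)\geq cN^n$ for a suitable $c>0$ and all $N\geq1$.
\end{proof}

\section{Algebras over regular local rings}
\label{sec:regular}

We deduce Theorem~\ref{thm:regular} from the following counterpart of Proposition~\ref{prop:lower}.
From now on lengths are taken over the indicated local ring.

\begin{proposition}
\label{prop:HH}
Let $(R,\fm,k)$ be a regular local ring of dimension~$d$.
Let $S$ be a nonzero connective $R$-algebra whose homotopy groups have finite length.
Then there is a constant $c>0$ such that
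\[
\sum_{i\leq N}\ell_R\bigl(\pi_i\HH(S/R)\bigr)\geq cN^d
\qquad\text{for all sufficiently large }N.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:regular} from Proposition~\ref{prop:HH}]
Let $S^e=S\otimes_RS^\op$ and $F^e=k\otimes_RS^e$.
The homotopy groups of~$S^e$ are finitely generated over~$R$, and $\pi_0S^e$ is local with residue field~$k$.
So $S$ has a minimal cell structure as an $S^e$-module.
It is obtained by repeatedly killing the lowest remaining homotopy group with a minimal set of generators.
The number of $j$-cells is
\[
\beta_j=\dim_k\pi_j(k\otimes_{S^e}S)=\dim_k\pi_j(k\otimes_{F^e}F)=\dim_k\pi_j(k\otimes_Fk).
\]
Hence $\HH(S/R)=S\otimes_{S^e}S$ has an exhaustive increasing filtration whose $j$-th quotient is a sum of $\beta_j$ copies of~$\Sigma^jS$.

Now localize at~$\fp$.
As $\fp$ is minimal in the support, $\bigoplus_i\pi_iS_\fp$ is a nonzero $R_\fp$-module of finite length, say~$\lambda$.
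The filtration gives
\[
\sum_{i\leq N}\ell_{R_\fp}\bigl(\pi_i\HH(S_\fp/R_\fp)\bigr)\leq\lambda\sum_{j\leq N}\beta_j.
\]
Apply Proposition~\ref{prop:HH} to the regular local ring~$R_\fp$, which has dimension~$\height\fp$.
This proves the inequality for large~$N$.
Since $\beta_0=1$, it holds for all $N\geq1$ after decreasing~$c$.
\end{proof}

The proof of Proposition~\ref{prop:HH} starts with a computation over the integers.
Let $P=\IS[z_1,\dots,z_d]$ be the spherical monoid ring of~$\IN^d$.
It is graded by~$\IN^d$, and we call this grading the \emph{weight}.
We view $\IS$ as a $P$-algebra through the projection to weight zero.
Then
\[
D=\IZ\wedge\THH(\IS/P)\simeq\HH(\IZ/\IZ[z_1,\dots,z_d])
\]
has as homotopy ring the divided power algebra on classes $\sigma_1,\dots,\sigma_d$ of degree~$2$.
Here $\sigma_i$ has the same weight as~$z_i$.
Let $\gamma_\alpha=\sigma^\alpha/\alpha!$ for $\alpha\in\IN^d$ be the standard basis.

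\begin{lemma}
\label{lem:divided}
As an equivariant $\IZ$-module, $D$ is the sum of the modules $\Sigma^{2|\alpha|}\IZ\cdot\gamma_\alpha$ with trivial action.
The image of $z^\alpha\in\pi_0P$ in $\pi_0D^{[N]}$ is $\pm\,\alpha!\,t^{|\alpha|}\gamma_\alpha$.
\end{lemma}

\begin{proof}
The part of~$D$ of weight~$\alpha$ has a single nonzero homotopy group.
The action on it is trivial because $B\IT$ is simply connected.

We have $\THH(\IS/P)\simeq\IS\wedge_{\THH(P)}P$.
In the weight of~$z_i$, the map $\THH(P)\to P$ is the collapse map $\Sigma^\infty\IT_+\to\IS$.
So the part of $\THH(\IS/P)$ of this weight is its cofiber~$S^\IC$, and $z_i$ is represented by the inclusion $S^0\to S^\IC$.
In homology this is the Euler class.
Hence $z_i=\pm t\sigma_i$, and the formula follows by multiplicativity.
\end{proof}

In the situation of Proposition~\ref{prop:HH}, a simple module over $\pi_0S$ is annihilated by~$\fm$.
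If $\delta$ is its dimension over~$k$, we obtain a map of $R$-algebras
\begin{equation}
\label{eq:rep}
S\TO\Mat_\delta(k)\simeq k\wedge\Mat_\delta(\IS).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:HH} when $k$ has characteristic~$p$]
There is a flat local map from $R$ to a complete regular local ring whose maximal ideal is generated by~$\fm$ and whose residue field is algebraically closed~\cite[Chapter~0, 10.3.1]{EGA}.
Base change along it preserves lengths and the dimension.
So we may assume that $R$ is complete and that $k$ is perfect.

Choose a regular system of parameters $z_1,\dots,z_d$.
It makes $R$ a commutative $P$-algebra with $R\wedge_P\IS\simeq k$.
Abbreviate $T(-)=\THH(-/P)$.
We estimate the length of $\pi_0T(S)^{[N]}$ in two ways.

\emph{The upper estimate.}
Let $E$ be the $(z_1,\dots,z_d)$-adic completion of~$T(R)$.
It is a commutative ring spectrum with $\IT$-action and, nonequivariantly, an $R$-algebra.
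By base change, $E\wedge_P\IS\simeq\THH(k)$.
So $E/(z_1^m,\dots,z_d^m)$ is a finite extension of copies of $\THH(k)$, and it has only even homotopy groups.
The same holds for the fibers of the transition maps between these quotients.
Hence $u$ lifts to~$\pi_2E$.

The powers of this lift define a map $\bigoplus_{j\geq0}\Sigma^{2j}R\to E$ of complete $R$-modules.
It is an equivalence modulo~$\fm$, and therefore an equivalence.
Thus $\pi_*E=R[u]$, and the cofiber of~$u$ is~$R$.

The $T(R)$-modules $T(S)$ and $T(k)$ vanish after inverting any~$z_i$.
So they are unchanged by base change to~$E$, and we regard them as equivariant $E$-modules.
Since $T(S)\wedge_{T(R)}R\simeq\HH(S/R)$, there is a cofiber sequence
\[
\Sigma^2T(S)\xrightarrow{\ u\ }T(S)\TO\HH(S/R).
\]
It implies that $\ell_R(\pi_mT(S))\leq\sum_{i\leq m}\ell_R(\pi_i\HH(S/R))$.

Let $\Lambda=\pi_0E^{[N]}$.
As $E$ has only even homotopy groups, $\Lambda\to\pi_0E=R$ is surjective.
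By Lemma~\ref{lem:fixed}\ref{i:filt} and~\ref{i:module},
\begin{equation}
\label{eq:above}
\ell_\Lambda\bigl(\pi_0T(S)^{[N]}\bigr)\leq N\sum_{i<2N}\ell_R\bigl(\pi_i\HH(S/R)\bigr).
\end{equation}

\emph{The lower estimate.}
By~\eqref{eq:rep} and Fact~\ref{facts:THH}\ref{i:Morita} there is a $\Lambda$-linear map
\[
\pi_0T(S)^{[N]}\TO\pi_0T(k)^{[N]}
\]
that sends the unit to~$\delta$.
Its image contains the elements $\delta p^bz^\alpha$ for all $b\geq0$ and $\alpha\in\IN^d$.

The $P$-algebra structure of~$k$ factors through~$\IS$.
So Fact~\ref{facts:THH}\ref{i:Z} gives equivariant equivalences
\[
T(k)\simeq\THH(k)\wedge\THH(\IS/P)\simeq\THH(k)\otimes_\IZ D.
\]
By Lemma~\ref{lem:divided} and~\eqref{eq:Witt},
\[
\pi_0T(k)^{[N]}=\bigoplus_{|\alpha|<N}W(k)/p^{N-|\alpha|}\cdot t^{|\alpha|}\gamma_\alpha,
\qquad
\delta p^bz^\alpha=\pm\,\delta p^b\alpha!\,t^{|\alpha|}\gamma_\alpha.
\]

Filter this $\Lambda$-module as in Lemma~\ref{lem:fixed}\ref{i:filt}.
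Since $T(k)$ has only even homotopy groups, the $j$-th quotient is $\pi_{2j}T(k)$.
This is a $k$-vector space with basis the elements $u^s\gamma_\alpha$ with $s+|\alpha|=j$, and $\Lambda$ acts on it through the surjection $\Lambda\to k$.

Put $s=b+\nu(\delta)+\nu(\alpha!)$.
Because $p=ut$, the leading term of $\delta p^bz^\alpha$ is a nonzero multiple of $u^s\gamma_\alpha$ whenever $s+|\alpha|<N$.
Different pairs $(b,\alpha)$ give different basis elements.
Since $\nu(\alpha!)\leq|\alpha|$, the length of the image is at least the number of pairs with $b+2|\alpha|<N-\nu(\delta)$.
For $N>\nu(\delta)$ this gives
\begin{equation}
\label{eq:below}
\ell_\Lambda\bigl(\pi_0T(S)^{[N]}\bigr)\geq\Bigl(\frac{N-\nu(\delta)}{2d+1}\Bigr)^{d+1}.
\end{equation}
The proposition follows from \eqref{eq:above} and~\eqref{eq:below}.
\end{proof}

\section{The case of residue characteristic zero}
\label{sec:zero}

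When $k$ has characteristic zero the factorials in Lemma~\ref{lem:divided} are units.
B\"okstedt periodicity is then not needed, and ordinary Hochschild homology suffices.

\begin{proof}[Proof of Proposition~\ref{prop:HH} when $k$ has characteristic zero]
Choose a regular system of parameters $z_1,\dots,z_d$, so that $k\simeq R\otimes_{\IZ[z_1,\dots,z_d]}\IZ$.
Base change gives an equivariant ring map $D\to\HH(k/R)$ that induces an isomorphism $k\otimes\pi_*D\cong\pi_*\HH(k/R)$.

By~\eqref{eq:rep} and Fact~\ref{facts:THH}\ref{i:Morita} there is an $R$-linear map
\[
\pi_0\HH(S/R)^{[N]}\TO\pi_0\HH(k/R)^{[N]}
\]
that sends the unit to~$\delta$.
Its image contains the elements $\delta z^\alpha$.
Filter the target as in Lemma~\ref{lem:fixed}\ref{i:filt}; the $j$-th quotient is $\pi_{2j}\HH(k/R)$.
By Lemma~\ref{lem:divided}, for $|\alpha|<N$ the leading term of $\delta z^\alpha$ is $\pm\,\delta\,\alpha!\,\gamma_\alpha$.
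These leading terms are linearly independent over~$k$.
With~\eqref{eq:length} we conclude that
\[
\sum_{j<N}\ell_R\bigl(\pi_{2j}\HH(S/R)\bigr)\ \geq\ \binom{N-1+d}{d}.
\qedhere
\]
\end{proof}

\end{document}
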